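\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[english]{babel}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\e}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Or}{\mathcal{O}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\sgn}{sgn}

\title{Polynuclear growth with a variable nucleation rate and the limits of Tracy-Widom universality}
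\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study polynuclear growth in $1+1$ dimensions, on a flat substrate or as a droplet, when the nucleation rate is an arbitrary smooth positive function of macroscopic space and time. The rate defines a Lorentzian metric. Away from shocks and focal points we prove that the height has a scaling limit with the KPZ exponents. The limit is the directed landscape in a quadratic potential, whose strength is the curvature of the metric along the characteristic. Conversely, the one-point limit laws determine the curvature. It follows that GOE or GUE statistics hold all along a characteristic if and only if the curvature vanishes there. On a flat substrate with a rate depending only on time, this means that the rate is constant. As applications we find the limit law of the longest increasing subsequence for samples from a smooth density, and for Mallows permutations with $q=e^{-\beta/n}$. The latter is not Tracy-Widom for any $\beta\neq0$.
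\end{abstract}

\section{Introduction}
In the polynuclear growth (PNG) model, islands of unit height nucleate at random on a surface, expand with speed one, and coalesce. In one space dimension the model belongs to the KPZ class, and it displays how this class splits into subclasses. If the nucleation rate is constant, the height after a time of order $N$ fluctuates on the scale $N^{1/3}$. The limit law is the GUE Tracy-Widom distribution $F_2$ for a droplet and the GOE distribution $F_1$ for a flat substrate~\cite{BDJ99,BR01,PS00}. Ferrari~\cite{Fer04} proved that on a flat substrate the top lines of the multilayer model reproduce the entire edge of the GOE spectrum. The spatial process was identified later~\cite{Sas05,BFS08}, and the heights in all geometries are now known to be functionals of one object, the directed landscape~\cite{DOV22,DV21}.

These results come from exact solutions, and one would like to know how far they extend. Here we let the nucleation rate vary on the macroscopic scale. In macroscopic units it is $2N^2\varrho(x,t)$, with $\varrho$ smooth and positive. Locally the dynamics is the same as before, but no exact solution is available. By a theorem of Deuschel and Zeitouni~\cite{DZ95}, the height $h_N(z)$ at a space-time point $z$ is $2N\tau$ to leading order, where $\tau$ is the maximal length of a curve ending at $z$ in the metric $\varrho\,(dt^2-dx^2)$. See \cite{BG91,Bac14} for this geometric reading, \cite{CC22} for rates of convergence, and \cite{Sjo23} for the limit shape of all the lines. The problem is to find
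\begin{equation}\label{question}
\lim_{N\to\infty}\Pb\big(h_N(z)\leq 2N\tau+\xi N^{1/3}\big).
\end{equation}
As far as we know it has been open, except when a change of variables makes the rate constant. For the droplet it asks for the fluctuations of the longest increasing subsequence in a sample from a non-uniform density.

One might expect the answer to be $F_1$ or $F_2$ up to an affine change of $\xi$. Tracy-Widom laws do persist in integrable models with inhomogeneities, see for instance~\cite{KPS19}. We prove that the limit (\ref{question}) exists, and that in general it is \emph{not} a Tracy-Widom law. The mechanism is simple. The nucleations which matter lie within distance $N^{-1/3}$ of the optimal curve. A change of coordinates makes the rate constant to first order around this curve, but the second order term is the curvature of the metric and cannot be removed. It modifies the rate by a relative amount $N^{-2/3}$, and so the height by $N^{1/3}$. The KPZ subclasses are therefore labelled by a function, the curvature along the optimal curve. We show that different functions give different subclasses, and that random matrix statistics correspond exactly to the function zero.

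The closest earlier work we know is that of Barraquand, Le Doussal and Rosso~\cite{BLR20}. At the level of theoretical physics, they relate the KPZ equation with time-dependent noise to the one in a quadratic potential, and they study cases where the two effects compensate.

\section{Main results}\label{sectMain}

\subsection{PNG model with a variable nucleation rate}
For points $p,q$ of the $(x,t)$-plane write $p\prec q$ if $q$ lies in the open forward light cone of $p$, and $p\preceq q$ if it lies in the closed one. A \emph{chain} is a finite set totally ordered by $\prec$. Given a point configuration, $L(p,q)$ is the maximal cardinality of a chain of its points in $\{z: p\prec z\prec q\}$.

Fix a smooth function $\varrho:\R^2\to(0,\infty)$. The nucleation events form a Poisson process of intensity $2N^2\varrho$. Let $\Sigma=\R\times\{0\}$ for the \emph{flat} geometry and $\Sigma=\{(0,0)\}$ for the \emph{droplet}. The PNG height is~\cite{PS00}
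\begin{equation}
h_N(z)=\max_{p\in\Sigma}L(p,z).
\end{equation}
More generally, let $\lambda_1(z)+\dots+\lambda_k(z)$ be the maximal cardinality of a union of $k$ chains of nucleation events lying between $\Sigma$ and $z$. By Greene's theorem, $\lambda_k(z)-k+1$ is the height of the $k$-th line of the multilayer PNG model, see~\cite{Fer04}.

The length of a $1$-Lipschitz curve $t\mapsto x(t)$ is $\int\sqrt{\varrho\,(1-\dot x^2)}\,dt$. For $p\preceq q$ let $d(p,q)$ be the maximal length of a curve from $p$ to $q$. The law of large numbers of~\cite{DZ95} states that
\begin{equation}\label{LLN}
L(p,q)/2N\to d(p,q)\quad\text{in probability.}
\end{equation}
We use some standard facts of Lorentzian geometry~\cite{BEE96}. Maximizers exist and $d$ is continuous. A longest curve from $\Sigma$ to a point in its future is a smooth timelike geodesic, which in the flat case leaves $\Sigma$ orthogonally.

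Fix such a point $z_*$. Let $\Gamma(s)=(x(s),t(s))$, $s\in[0,\tau]$, be a longest curve from $\Sigma$ to $z_*$, parametrized by length. We call it the \emph{characteristic}. The curvature along $\Gamma$ and the curvature of the substrate are
\begin{equation}\label{defK}
K(s)=\frac{(\partial_t^2-\partial_x^2)\ln\varrho}{2\varrho}\Big|_{\Gamma(s)},\qquad
b=\frac{\partial_t\varrho}{2\varrho^{3/2}}\Big|_{\Gamma(0)} .
\end{equation}
For the droplet we set $b=0$ instead. The \emph{Jacobi field} $J$ solves
\begin{equation}\label{Jacobi}
J''=KJ,\qquad (J(0),J'(0))=\begin{cases}(1,b)&\text{(flat),}\\ (0,1)&\text{(droplet).}\end{cases}
\end{equation}
For $K=0$ and $b=0$ it is $J_0(s)=1$, respectively $J_0(s)=s$.

We call $z_*$ \emph{regular} if $\Gamma$ is unique and $J>0$ on $(0,\tau]$. This excludes only the shocks of the macroscopic shape and the focal points of the characteristics. If $z_*$ is regular, then so is $\Gamma(s)$ for each $s\in(0,\tau]$.

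Finally we introduce coordinates adapted to $\Gamma$. Continue the geodesic slightly beyond $[0,\tau]$. The functions $P_\pm(s)=t(s)\pm x(s)$ have positive derivatives, and we extend them to diffeomorphisms of $\R$. Define $(u,s)$ by
\begin{equation}\label{coord}
t+x=P_+(s+u),\qquad t-x=P_-(s-u).
\end{equation}
Then $\Gamma(s)$ has coordinates $(0,s)$.

\subsection{Directed landscape}\label{sectDL}
The directed landscape~\cite{DOV22} is a random continuous function $\cL(x,s;y,t)$, $s<t$. Its restrictions to disjoint time intervals are independent, and
\begin{equation}\label{compo}
\cL(x,s;y,t)=\max_{w\in\R}\big(\cL(x,s;w,r)+\cL(w,r;y,t)\big),\qquad s<r<t.
\end{equation}
For a continuous function $\pi:[s,t]\to\R$ one sets
\[
\cL(\pi)=\inf\sum_i\cL\big(\pi(t_{i-1}),t_{i-1};\pi(t_i),t_i\big),
\]
the infimum being over all partitions of $[s,t]$. If $\cL(\pi)=\cL(\pi(s),s;\pi(t),t)$, then $\pi$ is an \emph{$\cL$-geodesic}. We need the following known results.
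\begin{itemize}
\item[(L1)] For $c,c'\in\R$ the field $\cL(x+cs+c',s;y+ct+c',t)+2c(y-x)+c^2(t-s)$ is again a directed landscape. So is $\alpha\cL(x/\alpha^2,s/\alpha^3;y/\alpha^2,t/\alpha^3)$ for $\alpha>0$. See~\cite{DOV22}.
\item[(L2)] For $(x,s)$ and $(y,t)$ in a bounded set there is a random $C<\infty$ such that $|\cL(x,s;y,t)+(y-x)^2/(t-s)|\leq C(t-s)^{1/4}$. See~\cite{DOV22}.
\item[(L3)] $\cL$-geodesics exist, and for fixed end points the geodesic is a.s.\ unique~\cite{DOV22}. Almost surely the following holds. If $\gamma$ is the unique geodesic between its end points, and $\gamma_m$ are geodesics whose end points converge to those of $\gamma$, then $\gamma_m(r)=\gamma(r)$ for each interior time $r$ and all large $m$. See~\cite[Section 3]{DSV22}.
\item[(L4)] The function $x\mapsto\cL(x,0;0,1)$ is the top curve of the parabolic Airy line ensemble. This ensemble has the strong Brownian Gibbs property with variance $2$~\cite{CH14}. The law of $\cL(x,0;0,1)+x^2$ is $F_2$, and that of $2^{2/3}\max_x\cL(x,0;0,1)$ is $F_1$~\cite{Joh03}.
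\item[(L5)] For a Poisson process of constant intensity $2N^2$,
\begin{equation}\label{resc}
N^{-1/3}\Big(L\big((N^{-1/3}x,s),(N^{-1/3}y,t)\big)-2N(t-s)\Big)
\end{equation}
converges in law to $\cL(x,s;y,t)$, uniformly on compact subsets of $\{s<t\}$~\cite{DV21}. If $q-p$ is timelike with Minkowski length $\ell$, then $\E(L(p,q)-2N\ell)^2\leq C(1+N\ell)^{2/3}$~\cite{BDJ99}.
\end{itemize}

Our limit object is the landscape in a quadratic potential,
\begin{equation}\label{defh}
\fh(y,s)=\sup_{\pi}\Big\{\cL(\pi)-\int_0^sK(r)\pi(r)^2\,dr-b\,\pi(0)^2\Big\}.
\end{equation}
The supremum is over the continuous $\pi:[0,s]\to\R$ with $\pi(s)=y$. For the droplet we also require $\pi(0)=0$. We write $\fh^0$ for the case $K=0$, $b=0$. Thus $s^{-1/3}\fh^0(0,s)$ has distribution function $F_1(2^{2/3}\xi)$ in the flat case and $F_2(\xi)$ for the droplet.

\subsection{Scaling limit}
The first theorem determines the limit (\ref{question}), together with the joint distributions in space and time.

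\begin{theorem}\label{thmLimit}
Let $z_*$ be regular. Let $z_N$ have coordinates $(u_N,s_N)$, with $N^{1/3}u_N\to y\in\R$ and $s_N\to s\in(0,\tau]$. Then $\fh(y,s)$ is a.s.\ finite and
\begin{equation}
\frac{h_N(z_N)-2Ns_N}{N^{1/3}}\longrightarrow\fh(y,s)\quad\text{in law.}
\end{equation}
The convergence holds jointly for finitely many such sequences.
\end{theorem}

The second theorem shows how the curvature is recorded in the limit law.

\begin{theorem}\label{thmTail}
Let $K$ be continuous and assume that $J>0$ on $(0,\tau]$. Then for $s\in(0,\tau]$
\begin{equation}\label{eqTail}
\lim_{\theta\to\infty}\frac{\E\, e^{\theta\fh(0,s)}}{\E\, e^{\theta\fh^0(0,s)}}=\sqrt{\frac{J_0(s)}{J(s)}} .
\end{equation}
\end{theorem}

Say that two laws have the same \emph{type} if they differ by an increasing affine map. The tails $1-F_\beta(\xi)\asymp\xi^{-3\beta/4}\exp(-\frac23\beta\xi^{3/2})$, $\beta=1,2$, follow from the formulas of~\cite{TW96}. Together with (\ref{eqTail}) they give
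\begin{equation}\label{Laplace}
\ln\E\exp\big(\theta s^{-1/3}\fh(0,s)\big)=\frac{\theta^3}{12}+\Or(1)-\begin{cases}0&\text{(flat),}\\ \frac32\ln\theta&\text{(droplet)}\end{cases}
\end{equation}
as $\theta\to\infty$. So if two variables of the form $s^{-1/3}\fh(0,s)$ have the same type, then the affine map is the identity and the geometries agree. By (\ref{eqTail}), \emph{the type of $\fh(0,s)$ determines $J(s)/J_0(s)$}. Since $K=J''/J$, and $b=J'(0)$ in the flat case, we obtain a classification: two models have one-point limits of the same type for all $s\in(0,\tau]$ if and only if they have the same geometry and the same $(K,b)$.

In particular, we can say exactly when the theorem of~\cite{Fer04} remains true along a characteristic.

\begin{theorem}\label{thmGOE}
Consider the flat geometry and let $z_*$ be regular. The following are equivalent.
\begin{itemize}
\item[(a)] $K=0$ on $[0,\tau]$ and $b=0$.
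\item[(b)] For every $s\in(0,\tau]$ the limit law of $h_N(\Gamma(s))$ has the type of $F_1$.
\item[(c)] For every $s\in(0,\tau]$ the variables $2^{2/3}(Ns)^{-1/3}(\lambda_k(\Gamma(s))-2Ns)$, $k\geq1$, converge jointly in law to the ordered points of the GOE edge process.
\end{itemize}
The same holds for the droplet, with $F_2$ and GUE, and without the factor $2^{2/3}$.
\end{theorem}

The effect is present even when the surface stays translation invariant.

\begin{corollary}\label{corTime}
Consider the flat geometry with $\varrho=\varrho(t)$, and let $T>0$. Then $z_*=(0,T)$ is regular, $\tau=\int_0^T\sqrt{\varrho}\,dt$, and $J(\tau)=\sqrt{\varrho(T)/\varrho(0)}$. In finite-dimensional distributions,
\[
N^{-1/3}\Big(h_N\big(yN^{-1/3}\varrho(T)^{-1/2},T\big)-2N\tau\Big)\longrightarrow\fh(y,\tau)+\frac{J'(\tau)}{J(\tau)}\,y^2 .
\]
The marginal of this stationary process can have the type of $F_1$ only if $\varrho(T)=\varrho(0)$. It has this type for all $T$ if and only if $\varrho$ is constant on $[0,\infty)$.
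\end{corollary}

We turn to permutations. For $\kappa>-\pi^2$ let $\chi_\kappa$ be the variable $\fh(0,1)$ for the droplet with constant curvature $K=\kappa$. Here $J(1)=\sinh(\sqrt\kappa)/\sqrt\kappa$ is strictly increasing in $\kappa$. So the $\chi_\kappa$ have pairwise different types, and only $\chi_0$ has the type of $F_2$.

\begin{corollary}\label{corPerm}
Let $\ell_n$ be the length of the longest increasing subsequence.
\begin{itemize}
\item[(a)] Sample $n$ independent points from a smooth positive density $\mu$ on $[0,1]^2$. Set $\varrho(x,t)=\mu(t+x,t-x)$, extended smoothly, and assume that $z_*=(0,1)$ is regular for the droplet. Then $n^{-1/6}(\ell_n-2\tau\sqrt n)\to\fh(0,\tau)$ in law.
\item[(b)] Fix $\beta\neq0$ and choose $\sigma\in S_n$ with probability proportional to $e^{-\beta\inv(\sigma)/n}$, where $\inv$ counts inversions. Set
\[
\kappa=\begin{cases}4\artanh^2\sqrt{1-e^{-\beta}},&\beta>0,\\ -4\arctan^2\sqrt{e^{-\beta}-1},&\beta<0,\end{cases}
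\qquad\tau=\sqrt{\frac{\kappa}{4\beta}} .
\]
Then $\tau^{-1/3}n^{-1/6}(\ell_n-2\tau\sqrt n)\to\chi_\kappa$ in law.
\end{itemize}
\end{corollary}

The measure in (b) is the Mallows measure with $q=e^{-\beta/n}$. Its law of large numbers is due to Mueller and Starr~\cite{MS13}. The fluctuations are given by $F_2$ for $q=1$, and are Gaussian for fixed $q<1$~\cite{BB17}. The question of what lies in between goes back to~\cite{MS13,BP15}. By (b), the law $F_2$ is already lost when $1-q$ is of order $1/n$.

Some questions remain open. We have no explicit formula for the new laws, and we do not treat irregular points. Also, a Tracy-Widom law at the single time $\tau$ forces $J(\tau)=J_0(\tau)$. This rules out every nonzero $(K,b)$ of one sign, but we do not know whether it forces $(K,b)=0$.

The plan is as follows. In Section~\ref{sectCoord} we rewrite the model in the coordinates (\ref{coord}). Section~\ref{sectIntensity} shows that a change of the intensity by $N^{-2/3}$ has a deterministic effect in the limit. In Section~\ref{sectLoc} we confine the long chains to a neighborhood of $\Gamma$. Theorems~\ref{thmLimit} and~\ref{thmTail} are proved in Sections~\ref{sectProof1} and~\ref{sectProof2}, and the remaining statements in Section~\ref{sectProof3}.

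\section{The model near the characteristic}\label{sectCoord}

\begin{lemma}\label{lemCoord}
The change of variables (\ref{coord}) preserves $\prec$. In the coordinates $(u,s)$ the nucleation events have intensity $2N^2\rho$, where
\begin{equation}\label{rho}
\rho(u,s)=1-K(s)u^2+\Or(|u|^3)
\end{equation}
uniformly for $s$ in a neighborhood of $[0,\tau]$. In the flat case $\Sigma$ is the graph $s=g(u)$ of a function with $g(u)=\frac12bu^2+\Or(|u|^3)$. For the droplet, $\Sigma$ is the origin.
\end{lemma}
\begin{proof}
The order is preserved because $P_\pm$ are increasing. Both $dt^2-dx^2$ and the area element acquire the factor $P_+'(s+u)P_-'(s-u)$. Hence $\rho=\varrho P_+'P_-'$, and the metric is $\rho\,(ds^2-du^2)$. The axis $u=0$ is parametrized by length, so $\rho(0,s)=1$. It is a critical point of the length, so $\partial_u\rho(0,s)=0$. The wave operator annihilates $\ln P_\pm'(s\pm u)$, and therefore
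\[
K(s)=\frac{(\partial_s^2-\partial_u^2)\ln\rho}{2\rho}\Big|_{(0,s)}=-\tfrac12\partial_u^2\rho(0,s).
\]
This gives (\ref{rho}). The flat substrate has equation $P_+(s+u)+P_-(s-u)=0$. Since $x'(0)=0$, its solution is $s=-t''(0)u^2/(2t'(0))+\Or(|u|^3)$. Differentiating $\varrho\,(t'^2-x'^2)=1$ at $s=0$ gives $t''(0)=-b\,t'(0)$.
\end{proof}

From now on we work in the $(u,s)$-plane, and we couple all intensities. Let $\Pi_N$ be a Poisson process of intensity $2N^2$ on $\R^2\times(0,\infty)$. For a function or constant $f$, let $\omega[f]$ be the set of $z$ such that $(z,\lambda)\in\Pi_N$ for some $\lambda\leq f(z)$. The nucleation events are $\omega[\rho]$.

Since $\Gamma(s)$ is regular, we may assume that $s_N\to\tau$ when we discuss a single sequence $z_N$. A \emph{path} is a broken line through the points $p\prec w_1\prec\dots\prec w_k\prec z_N$, where $p\in\Sigma$ and $w_i\in\omega[\rho]$. Its \emph{weight} is $k$, and its \emph{width} is the maximum of $|u|$ along it. Thus $h_N(z_N)$ is the maximal weight of a path. We will cut paths into pieces and bound the weight of each piece by a value of $L$. Each cut loses at most one point.

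\section{Small changes of the intensity}\label{sectIntensity}
For $a\in\R$ let $\cL_N^a$ be the field (\ref{resc}) computed from $\omega[1+aN^{-2/3}]$. Since $2N\sqrt{1+aN^{-2/3}}=2N+aN^{1/3}+o(1)$, it converges in law to $\cL+a(t-s)$ by (L5). We need to know that the \emph{same} landscape appears for all $a$. This does not follow from monotonicity. The added points contribute on the scale of the fluctuations, and their contribution could be random. The next proposition excludes this. Its proof exchanges time slabs one at a time, in the manner of Lindeberg. Such exchanges are used for the landscape in~\cite{DZ24}, with a different purpose.

\begin{proposition}\label{propRigid}
Let $(\cL,\cL')$ be a coupling of two directed landscapes such that the restrictions of the pair to disjoint time intervals are independent. Assume that $|\cL-\cL'|(x,s;y,t)\leq A(t-s)$ everywhere, for some constant $A$. Then $\cL=\cL'$ a.s.
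\end{proposition}
\begin{proof}
By continuity it suffices to treat fixed end points $p,q$. To simplify the notation let their times be $0$ and $1$. Divide $[0,1]$ into $m$ equal slabs, and let $\cL''$ be a third, independent landscape. Choose in each slab one of $\cL,\cL',\cL''$ and glue the pieces by (\ref{compo}). By the independence assumption, every deterministic choice yields a directed landscape. We call it a hybrid.

Let $X_k$ be the value from $p$ to $q$ in the hybrid which uses $\cL'$ in the first $k$ slabs and $\cL$ in the others. Set $\Delta_k=X_k-X_{k-1}$. Then
\[
\cL'(p;q)-\cL(p;q)=\sum_{k=1}^m\Delta_k,\qquad|\Delta_k|\leq A/m .
\]
Let $\mathcal F_k$ be generated by $\cL''$ and by the pair $(\cL,\cL')$ in all slabs except the $k$-th. In slab $k$ the fields $\cL$ and $\cL'$ have the same law and are independent of $\mathcal F_k$. Hence $\E(\Delta_k|\mathcal F_k)=0$.

For $j<k$ define $\Delta_j^{k}$ like $\Delta_j$, but with $\cL''$ in slab $k$. It is $\mathcal F_k$-measurable and bounded by $A/m$. So $\E(\Delta_j^k\Delta_k)=0$, and
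\begin{equation}\label{second}
\E\Big(\sum_{k=1}^m\Delta_k\Big)^2\leq\frac{A^2}{m}+\frac{4A^2}{m^2}\sum_{j<k}\Pb(\Delta_j\neq\Delta_j^k).
\end{equation}
By dominated convergence it is enough to show that $\Pb(\Delta_j\neq\Delta_j^k)\to0$ when $j=\lceil sm\rceil$ and $k=\lceil tm\rceil$, with $0<s<t<1$ fixed.

Choose $s<r_1<r<r_2<t$. Four hybrids enter $\Delta_j$ and $\Delta_j^k$, and they agree outside the slabs $j$ and $k$. Suppose that their four geodesics from $p$ to $q$ pass through one point $w$ at time $r$. Then each of the four values is the sum of a value from $p$ to $w$, which does not involve slab $k$, and a value from $w$ to $q$, which does not involve slab $j$. Hence $\Delta_j=\Delta_j^k$.

So let $\cM_m,\cM_m'$ be two of the four hybrids. We show that their geodesics agree at time $r$ with probability tending to one. The pairs $(\cM_m,\cM'_m)$ are tight. In any limit the two fields agree on all time intervals which avoid $s$ and $t$. By continuity and (\ref{compo}) they agree everywhere. Thus $\cM_m-\cM'_m\to0$ locally uniformly in probability.

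Realize all the pairs on one probability space so that $\cM_m=\cM$ does not depend on $m$. Let $\gamma$ and $\gamma_m$ be the geodesics of $\cM$ and $\cM'_m$. The point $\gamma_m(r_i)$ maximizes $x\mapsto\cM_m'(p;x,r_i)+\cM_m'(x,r_i;q)$, and its law does not depend on $m$. The limiting function has the unique maximizer $\gamma(r_i)$. Hence $\gamma_m(r_i)\to\gamma(r_i)$ in probability for $i=1,2$. For large $m$, the restriction of $\gamma_m$ to $[r_1,r_2]$ is an $\cM$-geodesic. The restriction of $\gamma$ is the unique $\cM$-geodesic between its end points. Applying (L3) along a.s.\ convergent subsequences, we get $\Pb(\gamma_m(r)=\gamma(r))\to1$.
\end{proof}

\begin{proposition}\label{propJoint}
The fields $\cL_N^a$, $a\in\mathbb Q$, converge jointly in law to $\cL+a(t-s)$, with a single directed landscape $\cL$.
\end{proposition}
\begin{proof}
Each field converges to a continuous limit. So the family has joint limits $(\cL^a)_{a\in\mathbb Q}$ along subsequences, and their restrictions to disjoint time intervals are independent.

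Let $a<a'$. The smaller point process is obtained from the larger one by deleting points independently with probability $(a'-a+o(1))N^{-2/3}$. For fixed end points, a longest chain of the larger process has $(2+o(1))N(t-s)$ points. It therefore loses $(2+o(1))(a'-a)(t-s)N^{1/3}$ of them, with $o(1)$ in probability. Hence
\[
0\leq\cL^{a'}-\cL^a\leq2(a'-a)(t-s),
\]
first at rational points and then everywhere. Proposition~\ref{propRigid} applies to $\cL^a-a(t-s)$ and $\cL^{a'}-a'(t-s)$.
\end{proof}

\section{Localization}\label{sectLoc}
Where $K<0$ the potential pushes paths away from $\Gamma$. It is the condition $J>0$ which keeps them close. Let $\cC$ be the space of continuous $f:[0,\tau]\to\R$ with $f(\tau)=0$, and also $f(0)=0$ for the droplet. Set
\begin{equation}\label{defQ}
U(f)=\int_0^\tau Kf^2\,ds+bf(0)^2,\qquad Q(f)=\int_0^\tau f'^2\,ds+U(f).
\end{equation}

\begin{lemma}\label{lemCoercive}
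If $J>0$ on $(0,\tau]$, there is $c_0\in(0,1)$ such that $Q(f)\geq c_0\|f\|_\infty^2$ and $Q(f)\geq c_0\int f'^2$ for all piecewise linear $f\in\cC$.
\end{lemma}
\begin{proof}
In the flat case, integration by parts gives $Q(f)=\int J^2((f/J)')^2$. For the droplet the same identity holds with any positive solution of $J''=KJ$ on $[0,\tau]$. Such a solution is obtained by raising $J(0)$ slightly. Since $f(\tau)=0$, the first bound follows from the Cauchy-Schwarz inequality. The second follows from the first and from $Q(f)\geq\int f'^2-C\|f\|_\infty^2$.
\end{proof}

\begin{proposition}\label{propLoc}
Fix $A>0$. Let $B_{N,R}$ be the event that some path has width larger than $RN^{-1/3}$ and weight at least $2Ns_N-AN^{1/3}$. Then
\[
\lim_{R\to\infty}\limsup_{N\to\infty}\Pb(B_{N,R})=0 .
\]
\end{proposition}
\begin{proof}
1) \emph{Widths larger than a constant $r_0>0$.} The pairs $(p,w)$ with $p\in\Sigma$, $p\preceq w\preceq z_*$ and $|u(w)|\geq r_0$ form a compact set. On this set $d(p,w)+d(w,z_*)<\tau$, because $\Gamma$ is unique. By continuity of $d$, we can cover it by finitely many open sets $\{p^-\prec p,\ w^-\prec w\prec w^+\}$ such that $d(p^-,w^+)+d(w^-,z^+)<\tau$ for some $z^+\succ z_*$. For large $N$ these sets also cover the pairs defined with $z_N$ in place of $z_*$. A path of width at least $r_0$ then has weight at most $L(p^-,w^+)+L(w^-,z^+)$ for one of the sets. By (\ref{LLN}) this is at most $2N(\tau-c)$, for some $c>0$, with probability tending to one.

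\medskip\noindent
2) \emph{Widths in $(r/2,r]$, where $RN^{-1/3}\leq r\leq2r_0$.} Let $\delta=\tau/m$ be small. We apply Lemma~\ref{lemUniform} with $\eta=\delta^2$ to finitely many pairs $(a,v)$. We take $a\in\delta\Z$ with $|a|\leq\|K\|_\infty+2$, and either $v=\pm\delta^{-1/2}$ or $v\in\delta\Z$ with $|v|\leq1/\delta$. With probability at least $1-C_\delta(Nr^3)^{-4/3}$ the bound (\ref{uniform}) holds for all these pairs. Assume that it does.

Take a path of width in $(r/2,r]$ and write it as $u=rf(s)$. Let $t_0$ be its starting time, $t_i=i\delta$ for $0<i<m$, and $t_m=s_N$. Set $f_i=f(t_i)$ and
\[
W=(\text{weight}-2Ns_N)/(Nr^2).
\]
By Lemma~\ref{lemCoord}, $2Nt_0=Nr^2(bf_0^2+\Or(r))$. Moreover $f_m=\Or(1/R)$. Below, $o(1)$ denotes terms which vanish, uniformly in the path, if we first let $N,R\to\infty$ and $r_0\to0$, and then $\delta\to0$.

Suppose first that $|f(t)-f(s)|\geq\delta^{1/4}$ for two times $s<t$ in one interval $[t_{i-1},t_i]$. Cut the path at $s$ and $t$. By (\ref{rho}), all its points lie in $\omega[1+ar^2]$ if $a\geq\|K\|_\infty+1$. Use (\ref{uniform}) with $v=0$ on the outer pieces, and with $v=\delta^{-1/2}\sgn(f(t)-f(s))$ on the middle one. This gives $W\leq C-2\delta^{-1/4}$, with $C$ independent of $\delta$. So $W\leq-1$ for small $\delta$.

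Otherwise cut the path at all the $t_i$. By (\ref{rho}), the points of the $i$-th piece lie in $\omega[1+a_ir^2]$ for an allowed value $a_i=-K(t_i)f_i^2+o(1)$. Choose an allowed $v_i$ within $\delta$ of $(f_i-f_{i-1})/\delta$. Summing (\ref{uniform}) over the pieces, we find
\[
W\leq-\sum_{i=1}^m\Big(\frac{(f_i-f_{i-1})^2}{\delta}+\delta K(t_i)f_i^2\Big)-bf_0^2+o(1)=-Q(\bar f)+o(1).
\]
Here $\bar f\in\cC$ interpolates the values $f_0,\dots,f_{m-1},0$ linearly at the times $i\delta$. Since $\|f\|_\infty>1/2$, we have $\|\bar f\|_\infty\geq1/4$. By Lemma~\ref{lemCoercive} we can fix $\delta$, and then $r_0$, such that $W\leq-c_0/32$ in both cases for all large $N$ and $R$.

Finally take $r=2^jRN^{-1/3}$, $j\geq1$. The exceptional probabilities add up to $\Or(R^{-4})$, and $c_0Nr^2/32>AN^{1/3}$ when $R$ is large.
\end{proof}

\section{Proof of Theorem~\ref{thmLimit}}\label{sectProof1}
It suffices to prove the convergence along a subsequence of any given sequence. By Proposition~\ref{propJoint} and Skorokhod's representation, we may then realize the $\Pi_N$ on one probability space so that, almost surely,
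\begin{equation}\label{as}
\cL_N^a\to\cL+a(t-s)\quad\text{locally uniformly, for all }a\in\mathbb Q .
\end{equation}
We show that $H_N=N^{-1/3}(h_N(z_N)-2Ns_N)$ converges in probability to $\fh=\fh(y,\tau)$. This also gives the joint convergence. In this section the transversal coordinate is $N^{1/3}u$.

\medskip\noindent
1) \emph{Short times.} Let $(x_N,t_N)\to(x,t)$ and $(x'_N,t'_N)\to(x',t')$, where the corresponding unscaled points are ordered by $\preceq$. Then
\begin{equation}\label{short}
\limsup_{N\to\infty}\cL_N^a(x_N,t_N;x'_N,t'_N)\leq a(t'-t)-\frac{(x'-x)^2}{t'-t}+C(t'-t)^{1/4},
\end{equation}
with $C$ from (L2). For $t=t'$ the right side is read as $-\infty$ if $x\neq x'$, and as $0$ if $x=x'$. For $t<t'$ the bound follows from (\ref{as}) and (L2). For $t=t'$, superadditivity bounds the value by
\[
\cL_N^a(x,t-\e;x_N',t_N')-\cL_N^a(x,t-\e;x_N,t_N).
\]
The limit of this is at most $-(x'-x)^2/\e+2C\e^{1/4}$, and we let $\e\to0$.

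\medskip\noindent
2) \emph{Upper bound.} Define $H_N^R$ like $H_N$, using only paths of width at most $RN^{-1/3}$. Let $\fh^R<\infty$ be the supremum (\ref{defh}) restricted to $\|\pi\|_\infty\leq R$. We claim that
\begin{equation}\label{upper}
\limsup_{N\to\infty}H_N^R\leq\fh^R .
\end{equation}
Pass to a subsequence realizing the upper limit, which we may assume is not $-\infty$. Let $\pi_N$ be rescaled optimal paths, extended by constants outside their time intervals. Their points lie in $\omega[1+aN^{-2/3}]$ for some fixed rational $a$.

Suppose that $|\pi_N(t_N')-\pi_N(t_N)|\geq\e$ along a subsequence, with $t_N'-t_N\to0$. Cutting at these two times and applying (\ref{short}) to the three pieces would give $H_N^R\to-\infty$. So this does not happen, and a subsequence of the $\pi_N$ converges uniformly to a continuous $\pi$.

Take a partition $0=t_0<\dots<t_m=\tau$ and rationals $a_i>\max_{[t_{i-1},t_i]}(-K\pi^2)$. Cut $\pi_N$ at $t_1,\dots,t_{m-1}$. By (\ref{rho}), for large $N$ the points of the $i$-th piece lie in $\omega[1+a_iN^{-2/3}]$. By Lemma~\ref{lemCoord}, the starting time of $\pi_N$ multiplied by $2N^{2/3}$ tends to $b\pi(0)^2$. Thus (\ref{as}) gives
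\[
\lim H_N^R\leq\sum_{i=1}^m\Big(\cL\big(\pi(t_{i-1}),t_{i-1};\pi(t_i),t_i\big)+a_i(t_i-t_{i-1})\Big)-b\pi(0)^2 .
\]
The sum of the $\cL$-terms decreases under refinement. So the infimum of the right side over the partitions and the $a_i$ is $\cL(\pi)-\int K\pi^2-b\pi(0)^2$. This proves (\ref{upper}).

\medskip\noindent
3) \emph{Lower bound.} We claim that
\begin{equation}\label{lower}
\liminf_{N\to\infty}H_N\geq\fh .
\end{equation}
Let $\pi$ be admissible in (\ref{defh}), and let $\e\in(0,1)$. Let $C$ be the constant of (L2) for the unit neighborhood of the graph of $\pi$. Choose $\delta=\tau/m$ so small that $4C\delta^{5/4}<\e^2$ and that $\pi$ oscillates by less than $\e/2$ between consecutive times $t_i=i\delta$. Choose rationals
\[
a_i<\min\big\{-K(t)w^2:\ t\in[t_{i-1},t_i],\ |w-\pi(t_{i-1})|\leq\e\big\}.
\]
Consider the points $(\pi(t_i),t_i)$. Move the first one vertically onto $\Sigma$, and replace the last one by $z_N$. Join the points $i-1$ and $i$ by a broken line through a longest chain of $\omega[1+a_iN^{-2/3}]$.

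Suppose that this line reaches distance $\e$ from $\pi(t_{i-1})$ for infinitely many $N$. We cut it there and use (\ref{short}) for the two pieces. For the whole line we use (\ref{as}) and (L2). The result is
\[
a_i\delta-\frac{\e^2}{4\delta}-C\delta^{1/4}\leq a_i\delta-\frac{\e^2}{\delta}+2C\delta^{1/4},
\]
which contradicts the choice of $\delta$. So for large $N$ each line stays within distance $\e$, and by (\ref{rho}) its points belong to $\omega[\rho]$. The lines form a path, and hence
\[
\liminf_{N\to\infty} H_N\geq\cL(\pi)+\delta\sum_{i=1}^ma_i-b\pi(0)^2 .
\]
We let the $a_i$ increase to their bounds, and then send $\delta\to0$ and $\e\to0$. This proves (\ref{lower}).

\medskip\noindent
4) \emph{Conclusion.} Testing (\ref{defh}) with an $\cL$-geodesic shows that $\fh>-\infty$. By (\ref{lower}), $H_N$ is bounded from below in probability. Proposition~\ref{propLoc} then gives
\[
\lim_{R\to\infty}\limsup_{N\to\infty}\Pb(H_N\neq H_N^R)=0 .
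\]
With (\ref{upper}) it follows that $H_N$ is tight, so $\fh<\infty$ by (\ref{lower}). Since $\fh^R\leq\fh$, it also follows that $\Pb(H_N>\fh+\e)\to0$ for every $\e>0$. Together with (\ref{lower}) this proves the theorem.\qed

\section{Proof of Theorem~\ref{thmTail}}\label{sectProof2}
We may take $s=\tau$. For a functional $V$ on $\cC$ set
\[
X[V]=\sup_{\pi\in\cC}\big(\cL(\pi)+V(\pi)\big).
\]
Then $\fh(0,\tau)=X[-U]$ with $U$ from (\ref{defQ}), and $\fh^0(0,\tau)=X[0]=:X^0$. Let $\gamma$ be a maximizer for $X^0$. Let $\Pb_\theta$ be the probability measure with density proportional to $e^{\theta X^0}$. We have to find the limit of $\E_\theta\,e^{\theta(X[-U]-X^0)}$.

We will see that under $\Pb_\theta$ the function $\sqrt{2\theta}\,\gamma$ becomes Brownian, and that the potential does not displace it. For the droplet, the Gaussian behavior of $\gamma$ in the upper tail was found in~\cite{Liu22,GHZ23}. We derive what we need, in both geometries, from the shear invariance, known in physics as statistical tilt symmetry~\cite{SVBO88}.

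\subsection{Consequences of the shear invariance}
For piecewise linear $\varphi\in\cC$ write $\ip{\varphi}{\pi}=\int_0^\tau\varphi'\,d\pi$. This is a finite linear combination of values of $\pi$, and every such combination has this form on $\cC$.

\begin{lemma}\label{lemShear}
Let $\theta>0$.
\begin{itemize}
\item[(a)] If $V=2\ip{\varphi}{\cdot}$, then $\E_\theta\,e^{\theta(X[V]-X^0)}=e^{\theta\ip{\varphi}{\varphi}}$.
\item[(b)] Let $e_1,\dots,e_k\in\cC$ be piecewise linear and orthonormal, and let $0\leq\nu_i<1$. If $V=\sum_i\nu_i\ip{e_i}{\cdot}^2$, then $\E_\theta\,e^{\theta(X[V]-X^0)}\leq\prod_i(1-\nu_i)^{-1/2}$.
\item[(c)] There are $\alpha>1$ and $C$, independent of $\theta$, with $\E_\theta\,e^{\theta(X[-\alpha U]-X^0)}\leq C$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Apply (L1) on each interval where $\varphi$ is linear. By independence, the field $\pi\mapsto\cL(\pi+\varphi)+2\ip{\varphi}{\pi}+\ip{\varphi}{\varphi}$ has the law of $\pi\mapsto\cL(\pi)$. Substituting $\pi+\varphi$ for $\pi$ shows that $X[V]$ has the law of $X^0+\ip{\varphi}{\varphi}$.

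(b) Let $\xi_i$ be independent standard Gaussians and $\varphi=\sum_i\sqrt{\nu_i/2\theta}\,\xi_ie_i$. Then $e^{\theta V(\pi)}=\E_\xi\,e^{2\theta\ip{\varphi}{\pi}}$. The supremum of an average is at most the average of the supremum. So (a) gives the bound $\E_\xi\exp(\sum_i\nu_i\xi_i^2/2)$, which is the stated product.

(c) Let $\bar\pi$ be the linear interpolation of $\pi$ on the mesh $\delta=\tau/m$, and let $\pi^\circ=\pi-\bar\pi$. By Lemma~\ref{lemCoercive}, $-U(\bar\pi)\leq(1-c_0)\ip{\bar\pi}{\bar\pi}$. We also have $\pi^\circ(0)=0$, $\int\bar\pi^2\leq\tau^2\ip{\bar\pi}{\bar\pi}$, and $2|\bar\pi\pi^\circ|\leq\e\bar\pi^2+(\pi^\circ)^2/\e$. Hence there are $\alpha>1$ and $C_1$, independent of $\delta$, such that
\[
-\alpha U(\pi)\leq\frac1\tau\int_0^\tau V_t(\pi)\,dt,\qquad V_t(\pi)=(1-\tfrac12c_0)\ip{\bar\pi}{\bar\pi}+C_1\pi^\circ(t)^2 .
\]
Here $\ip{\bar\pi}{\bar\pi}=\sum_i\ip{e_i}{\pi}^2$, where the $e_i$ are an orthonormal basis of the functions in $\cC$ which are linear on each mesh interval. There are at most $m$ of them. Further $\pi^\circ(t)=\ip{\varphi_t}{\pi}$, where $\varphi_t$ is a tent function on the mesh interval containing $t$. It is orthogonal to the $e_i$, and $\ip{\varphi_t}{\varphi_t}\leq\delta/4$.

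Fix $\delta$ with $C_1\delta/4\leq1-c_0/2$. Then (b) gives $\E_\theta\,e^{\theta(X[V_t]-X^0)}\leq(c_0/2)^{-(m+1)/2}$ for every $t$. Since $X[-\alpha U]\leq\tau^{-1}\int_0^\tau X[V_t]\,dt$, the claim follows from Jensen's inequality.
\end{proof}

\subsection{Nearly optimal functions}
Fix $A>0$ and define
\[
\cN_A=\{\pi\in\cC:\cL(\pi)\geq X^0-A/\theta\},
\]
\[
R_t=\sup_{\pi\in\cN_A}|\pi(t)|,\qquad D_t=\sup_{\pi\in\cN_A}|\pi(t)-\gamma(t)| .
\]

\begin{lemma}\label{lemPeak}
For all $t\in[0,\tau]$ and $\theta>0$ we have $\E_\theta\,e^{\theta R_t^2/2\tau}\leq\sqrt2\,e^A$. For each $t$, $\E_\theta(\theta D_t^2)\to0$ as $\theta\to\infty$.
\end{lemma}
\begin{proof}
Let $V(\pi)=\pi(t)^2/2\tau$. Then $R_t^2/2\tau\leq X[V]-X^0+A/\theta$. Moreover $\pi(t)=\ip{\varphi}{\pi}$ for some $\varphi$ with $\ip{\varphi}{\varphi}\leq\tau$. The first claim follows from Lemma~\ref{lemShear}(b) with $\nu_1\leq1/2$.

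Since $D_t\leq2R_t$ and $\Pb_\theta(R_t>1)\to0$, it remains to show that
\[
B=\{R_t\leq1,\ D_t>\delta\},\qquad\delta=\e\theta^{-1/2},
\]
satisfies $\Pb_\theta(B)\to0$ for each $\e>0$. We may assume $t<\tau$, and $t>0$ for the droplet. Let $\cA(x)=\cL(x,t;0,\tau)$ and $F(x)=\fh^0(x,t)$, with $F=0$ if $t=0$. These two processes are independent, and $X^0=\max(F+\cA)$. Set $F^*=\max_{[-1,1]}F$ and
\[
Y=\max\big\{\min(\cA(x),\cA(x')):\ x,x'\in[-1,1],\ |x-x'|\geq\delta\big\}.
\]
On $B$ we have $X^0\leq F^*+Y+A/\theta$. On the other hand, evaluating $F+\cA$ where $F^*$ is attained gives
\[
\E\,e^{\theta X^0}\geq e^{-\theta/(\tau-t)}\,\E\,e^{\theta F^*}\,\E\,e^{\theta\cA(0)} .
\]
Therefore
\begin{equation}\label{peak}
\Pb_\theta(B)\leq e^{\Or(\theta)}\,\E\,e^{\theta Y}/\E\,e^{\theta\cA(0)} .
\end{equation}

On the event $\{Y\geq\ell\}$, the leftmost and the rightmost point of $[-1,1]$ with $\cA\geq\ell$ bound a stopping domain of length at least $\delta$. By (L4) and scaling, on this domain $\cA$ is a Brownian bridge of variance $2$ conditioned to stay above another curve. Hence it dominates the unconditioned bridge. Looking at the midpoint, we get for $w>0$
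\[
\Pb(\max\cA\geq\ell+w)\geq\Pb(Y\geq\ell)\,\Pb\big(\sqrt{\delta/2}\,\xi\geq w\big),
\]
with $\xi$ a standard Gaussian. Take $w=\theta\delta/2$ and integrate against $\theta e^{\theta\ell}d\ell$. This yields
\[
\E\,e^{\theta Y}\leq e^{-\theta^2\delta/4+\Or(\ln\theta)}\,\E\,e^{\theta\max\cA}.
\]
By (L4) and the tails of $F_1$ and $F_2$, the ratio $\E\,e^{\theta\max\cA}/\E\,e^{\theta\cA(0)}$ grows polynomially in $\theta$. So (\ref{peak}) is at most $\exp(-\e\theta^{3/2}/4+\Or(\theta))$.
\end{proof}

\subsection{End of the proof}
Let $V$ be either $-U$, or $\sqrt{2/\theta}\,\ip{\psi}{\cdot}$ with a fixed piecewise linear $\psi\in\cC$. We claim that
\begin{equation}\label{linearize}
\E_\theta\,e^{\theta(X[V]-X^0)}-\E_\theta\,e^{\theta V(\gamma)}\longrightarrow0 .
\end{equation}
By Lemma~\ref{lemShear}, in both cases $\E_\theta\,e^{\theta(X[\alpha V]-X^0)}$ is bounded for some $\alpha>1$. For every $\pi\in\cC$,
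\begin{equation}\label{convex}
\cL(\pi)+V(\pi)-X^0\leq\tfrac1\alpha\big(X[\alpha V]-X^0\big)-\big(1-\tfrac1\alpha\big)\big(X^0-\cL(\pi)\big).
\end{equation}
In particular $e^{\theta(X[V]-X^0)}$ is bounded in $L^\alpha(\Pb_\theta)$, and so is the smaller variable $e^{\theta V(\gamma)}$.

By Lemma~\ref{lemPeak}, $\theta V(\gamma)$ is tight. So (\ref{convex}) shows that no $\pi\notin\cN_A$ does better than $\gamma$, except with a probability which is small for large $A$, uniformly in $\theta$. For fixed $A$, the same lemma gives
\[
\theta\sup_{\pi\in\cN_A}|V(\pi)-V(\gamma)|\to0\quad\text{in }L^1(\Pb_\theta).
\]
In the quadratic case we use here $|\pi(t)^2-\gamma(t)^2|\leq2R_tD_t$ and dominated convergence in $t$. Hence $\theta(X[V]-X^0-V(\gamma))\to0$ in probability. With the $L^\alpha$ bounds this proves (\ref{linearize}).

Set $B_\theta=\sqrt{2\theta}\,\gamma$. For linear $V$, Lemma~\ref{lemShear}(a) and (\ref{linearize}) show that $\E_\theta\,e^{\ip{\psi}{B_\theta}}$ is at most $e^{\ip{\psi}{\psi}/2}$ and converges to this value. The bound implies $\E_\theta(B_\theta(t)-B_\theta(s))^4\leq C(t-s)^2$, and so $B_\theta$ is tight in $\cC$. The convergence identifies its limit $B$. In the flat case $B$ is a standard Brownian motion run backwards from $B(\tau)=0$. For the droplet it is a standard Brownian bridge.

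Finally take $V=-U$, so that $\theta V(\gamma)=-U(B_\theta)/2$. By (\ref{linearize}) and uniform integrability,
\[
\lim_{\theta\to\infty}\E_\theta\,e^{\theta(X[-U]-X^0)}=\E\exp\Big(-\frac12\int_0^\tau KB^2\,ds-\frac b2B(0)^2\Big)=\sqrt{\frac{J_0(\tau)}{J(\tau)}} .
\]
The last equality is the classical formula for quadratic functionals of Brownian motion~\cite{GY60}, valid when $J>0$ on $(0,\tau]$.\qed

\section{Proof of Theorem~\ref{thmGOE} and of the corollaries}\label{sectProof3}

\begin{proof}[Proof of Theorem~\ref{thmGOE}]
Clearly (c) implies (b). If (b) holds, then $J=J_0$ on $(0,\tau]$ by the discussion of (\ref{Laplace}). This gives (a).

Assume (a). It is enough to prove (c) for $s=\tau$. Let $S_k=\lambda_1(z_*)+\dots+\lambda_k(z_*)$, and fix $\eta>0$. Define $S_k^\pm$ in the same way from the points of $\omega[1\pm\eta N^{-2/3}]$ above the straight substrate $s=\mp\eta N^{-2/3}$. These are flat PNG models with constant rate. By Ferrari's theorem~\cite{Fer04} and the tightness of the top line,
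\begin{equation}\label{Spm}
N^{-1/3}(S_k^\pm-2kN\tau)\longrightarrow2^{-2/3}\tau^{1/3}(\xi_1+\dots+\xi_k)\pm k(2+\tau)\eta
\end{equation}
jointly in $k$, where $\xi_1>\xi_2>\dots$ is the GOE edge process.

Fix $R$. By (a) and Lemma~\ref{lemCoord}, for large $N$ the three point sets which define $S_k^-$, $S_k$, $S_k^+$ are nested inside the strip $|u|\leq RN^{-1/3}$. In an optimal family for $S_k^-$, every chain has at least $S_k^--(k-1)S_1^-$ points. This is $2N\tau-\Or(N^{1/3})$ in probability. By Proposition~\ref{propLoc} for the constant rate, all these chains lie in the strip, up to an event whose probability vanishes as $N\to\infty$ and then $R\to\infty$. Hence $\Pb(S_k\geq S_k^-)\to1$.

By this and Theorem~\ref{thmLimit}, also $S_k-(k-1)S_1\geq2N\tau-\Or(N^{1/3})$ in probability. The same argument now gives $\Pb(S_k\leq S_k^+)\to1$. Letting $\eta\to0$ in (\ref{Spm}) proves (c).

For the droplet we keep the starting point fixed and use the GUE limit of~\cite{BOO00,Joh01,Oko00} in place of~\cite{Fer04}.
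\end{proof}

\begin{proof}[Proof of Corollary~\ref{corTime}]
The vertical segment is the only longest curve. Its length parameter is $S(t)=\int_0^t\sqrt\varrho$. By (\ref{defK}), the solution of (\ref{Jacobi}) is $J(S(t))=S'(t)/S'(0)>0$. Near $\Gamma$ the coordinates are $s\pm u=S(t\pm x)$. So the point $(yN^{-1/3}/S'(T),T)$ has $N^{1/3}u_N\to y$ and
\[
2N^{2/3}(s_N-\tau)\to y^2S''(T)/S'(T)^2=y^2J'(\tau)/J(\tau).
\]
The claims follow from Theorems~\ref{thmLimit} and~\ref{thmTail}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corPerm}]
(a) A Poisson process of intensity $n\mu$ on the square is the droplet model with $N=\sqrt n$. With probability tending to one, the sample can be placed between two Poisson processes of intensities $n(1\pm Cn^{-2/5})\mu$. Their parameters are $N=\sqrt n+\Or(n^{1/10})$, and $n^{1/10}=o(n^{1/6})$. We apply Theorem~\ref{thmLimit} to both.

(b) By Lemma~\ref{lemMallows} the same argument applies with the density $\mu$ of (\ref{Frank}). It remains to compute the geometry. From (\ref{Frank}) we get $\partial_x\partial_y\ln\mu=2\beta\mu$, so that $K=2\mu^{-1}\partial_x\partial_y\ln\mu=4\beta$.

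Let $c=|1-e^{-\beta}|^{1/2}$, $\xi=|1-e^{-\beta x}|/c$ and $\zeta=|1-e^{-\beta y}|/c$. In these variables the square is $[0,c]^2$, and the metric is
\[
\mu\,dx\,dy=\frac{d\xi\,d\zeta}{|\beta|\,(1-\sgn(\beta)\xi\zeta)^2}.
\]
Set $w=\sqrt{\xi\zeta}$. Along an increasing curve $\sqrt{d\xi\,d\zeta}\leq dw$, and where $w>0$ equality means $d\xi/\xi=d\zeta/\zeta$. Hence the diagonal is the only longest curve, and
\[
\tau=|\beta|^{-1/2}\int_0^c\frac{dw}{1-\sgn(\beta)w^2}.
\]
Thus $K\tau^2=\kappa>-\pi^2$, and the corner is regular. By the scaling in (L1), $\fh(0,\tau)$ has the law of $\tau^{1/3}\chi_\kappa$.
\end{proof}

\appendix
\section{Appendices}

\subsection{A uniform bound on chains}
The following bound is proved by extending chains to fixed end points, as in~\cite{BSS14}.

\begin{lemma}\label{lemUniform}
Fix $a,v\in\R$ and $\eta>0$. There are $r_1,C>0$ such that the following holds for $N\geq1$ and $0<r\leq r_1$, with probability at least $1-C(Nr^3)^{-4/3}$. For all $p=(rx,s)\preceq q=(ry,t)$ in $[-r,r]\times[-1,\tau+1]$, the process $\omega[1+ar^2]$ satisfies
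\begin{equation}\label{uniform}
L(p,q)\leq2N(t-s)+Nr^2\big((a+v^2)(t-s)-2v(y-x)+\eta\big).
\end{equation}
\end{lemma}
\begin{proof}
We may assume that $Nr^3$ is large. The function
\[
Z(p,q)=\frac{L(p,q)-2N(t-s)}{Nr^2}-(a+v^2)(t-s)+2v(y-x)
\]
is superadditive. For bounded $x,y$ and $\frac12\leq t-s\leq\tau+4$, the moment bound in (L5) gives
\begin{equation}\label{Zexp}
Z(p,q)=-\frac{(y-x-v(t-s))^2}{t-s}+\Or(r^2)+\xi,\qquad\E\,\xi^2\leq C(Nr^3)^{-4/3}.
\end{equation}

Divide $[-1,1]\times[-1,\tau+1]$ into finitely many small boxes. It suffices to treat the pairs $p\preceq q$ with $(x,s)$ in one box, of center $(x_0,s_0)$, and $(y,t)$ in one box, of center $(y_0,t_0)$. Set
\[
p^-=(r(x_0-v),s_0-1),\qquad q^+=(r(y_0+v),t_0+1).
\]
If the boxes and $r_1$ are small, then by (\ref{Zexp}) each of $Z(p^-,p)$ and $Z(q,q^+)$ exceeds $-\eta/4$ with probability at least $1/2$.

Since $L$ is lower semicontinuous, we may let $p$ and $q$ range over finite sets, provided the bound does not depend on these sets. Order the points $q$ by increasing time. The event that $q$ is the first one with $Z(p,q)>\eta$ for some $p$ is independent of $Z(q,q^+)$. Hence
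\[
\Pb\big(\exists\,p,q:\ Z(p,q)>\eta\big)\leq2\,\Pb\big(\exists\,p:\ Z(p,q^+)>3\eta/4\big).
\]
Ordering the points $p$ by decreasing time, we bound the right side in the same way by $4\,\Pb(Z(p^-,q^+)>\eta/2)$. By (\ref{Zexp}) this is at most $C(Nr^3)^{-4/3}$.
\end{proof}

\subsection{Mallows permutations and Poisson points}
The limiting density $\mu$ of Mallows permutations was found by Starr~\cite{Sta09}. With $G$ its distribution function,
\begin{equation}\label{Frank}
\begin{aligned}
G(x,y)&=-\frac1\beta\ln\Big(1-\frac{(1-e^{-\beta x})(1-e^{-\beta y})}{1-e^{-\beta}}\Big),\\
\mu(x,y)&=\partial_x\partial_yG=\frac{\beta}{1-e^{-\beta}}\,e^{-\beta(x+y-2G(x,y))}.
\end{aligned}
\end{equation}
Let $w_1,\dots,w_n\in[0,1]^2$ have joint density proportional to $e^{-\beta I/n}$, where $I$ counts the pairs whose two coordinates are in opposite order. The permutation $\sigma$ induced by these points has the law of Corollary~\ref{corPerm}(b). The two sets of coordinates are uniform samples, independent of $\sigma$.

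\begin{lemma}\label{lemMallows}
Let $\e=n^{-2/5}$. There are a constant $C$ and a coupling with Poisson processes $\omega^\pm$ of intensities $n(1\pm C\e)\mu$ such that $\omega^-\subset\{w_1,\dots,w_n\}\subset\omega^+$ with probability tending to one.
\end{lemma}
\begin{proof}
Let $G_n$ be the empirical distribution function of the points, and let $B=\{\|G_n-G\|_\infty>\e\}$. We first show that $\Pb(B)=\Or(1/n)$.

Fix $y\in\{1/n,\dots,1\}$ and let $H_k=\#\{i\leq k:\sigma(i)\leq ny\}$. Given $\sigma(1),\dots,\sigma(k)$, the value $\sigma(k+1)$ is the $j$-th smallest unused one with probability proportional to $e^{-\beta j/n}$. So $H_{k+1}=H_k+1$ with conditional probability $f(k/n,H_k/n)$, where
\[
f(x,c)=\frac{1-e^{-\beta(y-c)}}{1-e^{-\beta(1-x)}} .
\]
This function decreases in $c$, and $\partial_xG=f(x,G)$ by (\ref{Frank}). Set $E_k=H_k-nG(k/n,y)$. An increment of $E_k$ is then the sum of an increment of a martingale $M_k$ with bounded steps, a drift whose sign is opposite to that of $E_k$, and an error $\Or(1/n)$. Looking at the last sign change before $k$, we get $|E_k|\leq2\max_j|M_j|+\Or(1)$.

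By Azuma's inequality, $|E_k|\leq n^{11/20}$ for all $k$ and $y$, outside an event of probability $\Or(1/n)$. The same accuracy holds for the counting functions of the two uniform samples. Since $G$ is Lipschitz, $\Pb(B)=\Or(1/n)$.

Given all the other points, $w_k$ has a density proportional to
\[
\exp\big(-\beta[G_n(x,1)+G_n(1,y)-2G_n(x,y)]+\Or(1/n)\big).
\]
By (\ref{Frank}) this density is $\mu\cdot(1+\Or(\e+\mathbf 1_B))$, uniformly on the square. Averaging, the density of $w_k$ given $w_1,\dots,w_{k-1}$ is
\[
\mu\cdot\big(1+\Or(\e+\Pb(B\,|\,w_1,\dots,w_{k-1}))\big).
\]
By Doob's inequality, all these conditional probabilities are at most $\e$, except on an event of probability at most $\Pb(B)/\e\to0$.

Finally take a unit Poisson process of triples (position, height, time) in $[0,1]^2\times(0,\infty)^2$. Generate $w_k$ as the position of the next triple in time whose height lies below the current conditional density. Triples are accepted at rate one. So, with probability tending to one, the $n$-th acceptance occurs between the times $n(1-\e)$ and $n(1+\e)$, and all the densities lie between $(1-C'\e)\mu$ and $(1+C'\e)\mu$. The sample then contains all positions with height below $(1-C'\e)\mu$ and time below $n(1-\e)$. It is contained in the set defined in the same way with plus signs. This proves the lemma for a suitable $C$.
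\end{proof}

\end{document}
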